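\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
We construct 5d static vacuum black holes that are asymptotic to the AdS soliton and have a spherical horizon of any prescribed area. These are the plasma balls whose existence was conjectured by Aharony, Minwalla and Wiseman.

As the area tends to infinity, we show that the temperature tends to the deconfinement temperature, that the inner part of the ball converges to the black brane, and that its rim converges to a domain wall.
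\end{abstract}

\title{Static black holes localized in the 5d AdS soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A static vacuum black hole is a Lorentzian Einstein metric $-V^2dt^2+g_\Sigma$ whose lapse $V$ vanishes on a hypersurface, called the horizon. If the horizon is connected and non-degenerate, then replacing $-dt^2$ by the metric of a suitable circle gives a smooth Riemannian Einstein metric, and conversely. We work with the Riemannian metric, in dimension five, normalized by $\Ric=-4g$.

The AdS soliton \cite{HM,Witten} is the metric
\begin{equation}\label{soliton}
g_\beta=\frac{db^2}{b^2F}+a^2d\theta_3^2+\frac{\beta^2b^2}{4}\big(dr^2+r^2d\theta_1^2+d\theta_2^2\big),\qquad F=1-b^{-4},\quad a=\tfrac12b\sqrt F,
\end{equation}
on $\mathbb C\times S^1\times\mathbb C=\{(re^{i\theta_1},\theta_2,ae^{i\theta_3})\}$. All angles have period $2\pi$, and $\theta_2$ is the time. The conformal infinity is the flat product of $\R^2$ with circles of lengths $2\pi\beta$ and $2\pi$, and $1/(2\pi\beta)$ is called the temperature. Exchanging the roles of the two circles gives the black brane, whose horizon is non-compact. At the deconfinement temperature, where $\beta=1$, the two Riemannian metrics are isometric.

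Aharony, Minwalla and Wiseman \cite{AMW} conjectured that there is a one-parameter family of static black holes with compact horizon that are asymptotic to the soliton. They are known as plasma balls, after their holographic duals. The conjecture also describes the large ones: they should look like the black brane at the deconfinement temperature inside, and like a domain wall between the brane and the soliton near the rim.

The wall was found numerically in \cite{AMW}, and the black holes were found numerically by Figueras and Tunyasuvunakool \cite{FT}. Emparan and Milanesi \cite{EM} gave an exact solution of a different, 4d model, in which the soliton is replaced by a cut-off. To our knowledge there has been no proof of existence of either the balls or the wall. Static black holes near the Kottler metrics were constructed by Anderson, Chru\'sciel and Delay \cite{ACD}, but a plasma ball of general size is not close to an explicit solution.

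Our first theorem gives plasma balls of all sizes. The metrics have the form
\begin{equation}\label{ansatz}
g=h+a_1^2d\theta_1^2+a_2^2d\theta_2^2+a_3^2d\theta_3^2,
\end{equation}
where $h$ is a metric and the $a_i$ are functions on a surface $N$. The area of a horizon means its 3-dimensional volume.

\begin{theorem}\label{main}
For every $A>0$ there are $\beta>0$ and a complete metric \eqref{ansatz} on $\R^2\times S^3$ with $\Ric=-4g$, such that:
\begin{enumerate}
\item The horizon $\{a_2=0\}$ is a 3-sphere of area $A$.
\item The map $\Psi=\big((a_1/a_2)e^{i\theta_1},\theta_2,a_3e^{i\theta_3}\big)$ is a diffeomorphism between the complements of compact subsets of $\R^2\times S^3$ and $\mathbb C\times S^1\times\mathbb C$. For every $k\ge0$, we have $|\nabla^k(g-\Psi^*g_\beta)|_g\to0$ at infinity.
\end{enumerate}
\end{theorem}

Our second theorem describes the large balls. We call the circle $\{a_1=a_2=0\}$ the center, the circle $\{a_2=a_3=0\}$ the rim, and the distance between them in the horizon the radius.

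\begin{theorem}\label{large}
Let $g_j$ be metrics constructed in the proof of Theorem \ref{main}, with areas $A_j\to\infty$, parameters $\beta_j$ and radii $R_j$. Then $\beta_j\to1$ and $A_j/R_j^2\to\pi^2$. Moreover, with the $\theta_1$-circles opening up to lines:
\begin{enumerate}
\item Based at horizon points whose distances to the center and the rim tend to infinity, $g_j$ converges smoothly to the black brane with $\beta=1$.
\item Based at the rim, a subsequence converges smoothly to a domain wall, that is, a complete Einstein metric that tends to the black brane in one direction and to the soliton in the other.
\end{enumerate}
\end{theorem}

\begin{cor}\label{wall}
There is a 5d domain wall between the black brane and the AdS soliton whose conformal infinity is the flat product of $\R^2$ and a square torus.
\end{cor}

The conjecture in \cite{AMW} labels the black holes by their mass. We label them by area, and we do not prove the rates of decay that are needed to define the mass. We also do not treat uniqueness, stability, or other dimensions.

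The paper is organized as follows. In Section \ref{s2} we construct Einstein metrics on compact manifolds with boundary by Schauder's fixed point theorem. We use isothermal coordinates on $N$ and Wiseman's observation \cite{Wiseman} that the constraints then satisfy the Cauchy-Riemann equations. We then prove estimates that are uniform as the boundary moves to infinity. The main one is a maximum principle for the gradients of $\log(a_i/a_j)$, weighted by the size of the smallest circle. Estimates on the orbit surface also underlie the recent constructions of compact toric Einstein 4-manifolds \cite{LS,Ozuch}, although we do not use those results.

In Section \ref{s3} we show that the limits which occur at the ends of $N$ are the soliton and hyperbolic space. In Section \ref{s4} we prove the theorems. The area is held fixed along the approximating sequence, which keeps the limit away from the explicit solutions. This way of normalizing a limit by a continuity argument was used by Lai \cite{Lai} for steady Ricci solitons.

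\section{A family of Einstein metrics with boundary}\label{s2}

In this section we construct the approximating metrics and estimate them. The letters $c,C$ denote positive constants that may change from line to line, and $f\asymp f'$ means $cf\le f'\le Cf$. We freely use the gradient estimate and Harnack inequality of Cheng and Yau \cite{CY}.

\subsection{Preliminaries}
A maximal boundary arc of $N$ on which some $a_i$ vanishes is called a \emph{rod}. The metric \eqref{ansatz} is smooth if rods meet at right angles and if, under reflection in a rod $\{a_i=0\}$, the function $a_i$ is odd with $|\nabla a_i|=1$ on the rod, while $h$ and the other $a_j$ are even. Put
\[
u_i=\log a_i,\quad \rho=a_1a_2a_3=e^{3T},\quad w=(u_i-T)_{i=1}^3,\quad m=\Big(\sum a_i^{-1}\Big)^{-1},\quad \omega_i=\frac m{a_i}.
\]
The map $w$ takes values in the plane $\{\sum w_i=0\}$, to which we give the norm $|w|^2=\frac16\sum w_i^2$. Then $u_i=T+2\langle w,e_i\rangle$, where $e_1=(2,-1,-1)$ and its permutations $e_2,e_3$ are unit vectors.

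Gradients, Hessians and the Gauss curvature $K$ refer to $h$, while $\Delta=\Delta_h+3\nabla T\cdot\nabla$ is the Laplacian of $g$. The Einstein equations are
\begin{equation}\label{einstein}
\Delta u_i=4,\qquad \sum a_i^{-1}\nabla^2a_i=(K+4)h.
\end{equation}
With $\gamma=|\nabla T|$, they give $\Delta w=0$, $\Delta_hT=4-3\gamma^2$, and
\begin{equation}\label{hess}
K=2+3|\nabla w|^2-3\gamma^2,\qquad \nabla^2T=(2+|\nabla w|^2-\gamma^2)h-dT^2-2\langle dw,dw\rangle .
\end{equation}
Where $\gamma\ne0$, let $n=\nabla T/\gamma$, and let $t$ and $k=\dv_hn$ be the unit tangent and the curvature of the level curves of $T$. Subscripts denote derivatives. With $p=w_t$ and $q=w_n$ we have
\begin{equation}\label{frame}
\gamma_n=2-2\gamma^2+|p|^2-|q|^2,\quad \gamma_t=-2\langle p,q\rangle,\quad \gamma k=2-\gamma^2+|q|^2-|p|^2.
\end{equation}
So the level hypersurfaces of $T$ have mean curvature
\begin{equation}\label{H}
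H=k+3\gamma\ge2(\gamma+\gamma^{-1})-|p|^2/\gamma .
\end{equation}
We will use the following identity, valid on any surface:
\begin{equation}\label{bochner}
\Delta_h\log|\nabla v|=K+\dv_h\big(\Delta_hv\,\nabla v/|\nabla v|^2\big).
\end{equation}

\begin{lem}\label{key}
Regard $z=|\langle\nabla w,e\rangle|$ as a function of an interior point of $N$ and a unit vector $e$. Then neither $mz$ nor $e^Tz$ has a positive local maximum.
\end{lem}

\begin{proof}
Let $\nu=\langle\nabla w,e\rangle/z$. By \eqref{bochner} and \eqref{hess},
\begin{equation}\label{logz}
\Delta\log z=-4+6|w_\nu|^2+12T_\nu^2+6T_\nu(\log z)_\nu .
\end{equation}
The vector $\bar e=\sum\omega_ie_i$ has norm less than one, and
\[
\nabla\log m=\nabla T+2\langle\nabla w,\bar e\rangle,\qquad \Delta\log m=4-4\sum\omega_i|\langle\nabla w,e_i-\bar e\rangle|^2 .
\]
At a local maximum of $mz$, the number $z$ is the operator norm of $dw$, and $w_\nu=ze$. Hence
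\[
\Delta\log(mz)\ge6z^2+6T_\nu^2-12|T_\nu||\bar e|z-4(1-|\bar e|^2)z^2\ge2(1-|\bar e|^2)z^2>0,
\]
a contradiction. At a local maximum of $e^Tz$ we get $\Delta\log(e^Tz)=6z^2+6T_\nu^2>0$.
\end{proof}

Next we introduce two functions that measure the pressure. The first is $Q=e^{4T}(\gamma^2-1)$. By \eqref{hess},
\begin{equation}\label{dQ}
\nabla Q=2e^{4T}\big(|\nabla w|^2\nabla T-2\langle dw(\nabla T),\nabla w\rangle\big).
\end{equation}
For the second, write the soliton in the form \eqref{ansatz} using Cartesian coordinates on $\R^2$. Then $p=0$ and, for a constant $\Pi$,
\begin{equation}\label{model}
\gamma=\frac{F+2}{3\sqrt F},\qquad \rho=\Pi^{3/4}\sqrt F(1-F)^{-3/4},\qquad |q|=\frac{2(1-F)}{3\sqrt F}.
\end{equation}
On any solution, the first two formulas define functions $F$ and $\Pi$ on $\{\gamma>1\}$. We set $\Pi=0$ elsewhere. Then $\Pi/Q\to3$ as $\gamma\searrow1$. Also $\Pi$ is smooth across the open rods, equals $(|\nabla\rho|/2)^{4/3}$ on them, and tends to zero at the corners.

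\begin{lem}\label{pressure}
Locally on $\{\gamma>1\}$, including the open rods, $\Delta\Pi\ge-C|\nabla\Pi|$. If $dw$ has rank at most one, then $|\Delta\Pi|\le C|\nabla\Pi|$ there, and $|\Delta Q|\le C|\nabla Q|$ locally on $\{0<\gamma<\infty\}$.
\end{lem}

\begin{proof}
Applying \eqref{bochner} to $T$ gives
\begin{equation}\label{gamma}
\Delta\log\gamma+(8\gamma^{-2}-3)\gamma_n=2+3|\nabla w|^2-3\gamma^2+\gamma^{-2}(4-3\gamma^2)^2 .
\end{equation}
By \eqref{frame}, $|\nabla w|^2\ge|\nabla\gamma+2(\gamma^2-1)n|$, with equality when $dw$ has rank at most one. This turns \eqref{gamma} into an inequality, or an equation, for $\gamma$ and $T$ alone.

Write $\gamma=\Gamma(T-f)$, where $f=\frac14\log\Pi$ and $\Gamma'<0$, and use $\Delta T=4$, $|\nabla T|=\Gamma$. The terms without derivatives of $f$ cancel, because the soliton is a solution. This proves the claims for $\Pi$ off the rods. Near an open rod, $\Gamma'/\Gamma=-3+O(\Gamma^{-2})$ and $(\Gamma'/\Gamma)'=O(\Gamma^{-2})$. The only unbounded coefficient then occurs in the term $3\Gamma'f_n$, which appears on both sides and cancels. The proof for $Q$ is the same, since $\gamma^2=1+Qe^{-4T}$ solves the equation for each constant $Q$.
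\end{proof}

\begin{lem}\label{interior}
\begin{enumerate}
\item If $\Ric=-4\epsilon^2g$, then $|\nabla u_i|\le C(\epsilon+d^{-1})$, where $d$ is the distance to the union of $\{a_i=0\}$ and the boundary of the 5-manifold.
\item Let $\epsilon=1$. For each $B$ there are $D,c>0$ with the following property. If a closed $D$-ball in the interior of $N$ is compact and $\operatorname{osc}w\le B$ on it, then $\Delta_hT\ge c$ at its center.
\end{enumerate}
\end{lem}

\begin{proof}
The $g$-Hessian of $u_i$ has the eigenvalue $|\nabla u_i|^2$ in the direction of $\theta_i$. So Bochner's formula gives $\frac12\Delta|\nabla u_i|^2\ge|\nabla u_i|^4-4\epsilon^2|\nabla u_i|^2$, and (1) follows by the usual cutoff argument. By \eqref{einstein} and \eqref{hess}, the curvature and all derivatives of the $u_i$ are then bounded away from $\partial N$, and we can take smooth limits on local covers.

If (2) fails, then after moving the centers we find balls of radii tending to infinity on which $\sup\gamma$ is attained at the center up to $o(1)$, with $\gamma^2\ge\frac43-o(1)$ there. By \eqref{frame} we can rewrite \eqref{gamma} as
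\[
\Delta\log\gamma+(8\gamma^{-2}-6)\gamma_n=6|q|^2+4\gamma^{-2}(3\gamma^2-4)(\gamma^2-1).
\]
By the strong maximum principle, $\gamma^2\to\frac43$ and $q\to0$ on concentric balls of any fixed radius. Then $|p|^2\to\frac23$ by \eqref{frame}, and $p_t\to0$ since $\Delta w=0$. This contradicts $\operatorname{osc}w\le B$.
\end{proof}

\begin{lem}\label{flat}
Let \eqref{ansatz} be smooth, complete, non-compact and Ricci-flat with bounded curvature. Suppose that $N$ has a rod, and that it is a pointed limit of annuli whose rods lie on one boundary circle. Then $N$ is parabolic. If no rod is compact, then $g$ is flat.
\end{lem}

\begin{proof}
With two ends, $g$ would split as the product of a line and a compact Ricci-flat manifold, on which no nontrivial Killing field vanishes. So $N$ has one end, and is a half-plane or a half-cylinder. Write $h=e^{2\lambda}|dZ|^2$, and mark Euclidean operators by the subscript $0$. In the Ricci-flat case $\rho$ is harmonic and $\Delta_0(\lambda+T)=-3|\nabla_0w|^2$.

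Suppose that the ideal boundary contains an arc, and let $\delta$ be the distance to it in a half-disc chart. Near the arc, $\rho\ge c\delta$ by Hopf's lemma, and $e^\lambda\ge c/\delta$ by the gradient estimate for the harmonic function $\delta$. So the superharmonic function $\lambda+T$ tends to $+\infty$ along an arc, which is impossible. Hence $N$ is parabolic.

If no rod is compact, we may take $N=\{Z=x+iy:y\ge0\}$ and $\rho=y$, with at most one corner, at $0$. Let $U_i$ be the functions $u_i$ of the flat metric with the same rods. Each of them is $0$, $\log y$ or $\frac12\log(|Z|\pm x)$. Then $v_i=u_i-U_i$ is an axisymmetric harmonic function on all of $\R^3$. The gradient estimate for $\log|Z|$ on the double of $N$ shows that $\lambda+2\log|Z+i|$ is bounded below. So the Riesz representation of $\lambda+T+2\log|Z+i|$ on $\{y>\delta\}$, $\delta\le1$, gives
\[
\int_{y>2\delta}\frac{y\,|\nabla_0w|^2}{1+|Z|^2}\,dx\,dy\le C(1+|\log\delta|).
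\]
Multiply by $\delta$, sum over dyadic $\delta$, and use $|\nabla_0U_i|\le1/y$. We find that the function $\min(y,1)|\nabla_0v_i|^2/(1+|Z|^2)$ is integrable on $\R^3$. By the Cauchy-Schwarz inequality, the average of $|\nabla_0v_i|$ over a ball of radius $R$ is $O(R^{-1/2})$. Hence $v_i$ is constant. The trace-free part of \eqref{einstein} now determines $\lambda$ up to a constant, so $g$ is flat.
\end{proof}

\subsection{The construction}
Fix $A>0$, $0<\ell_-<\ell_+$, $L\ge2\ell_++2$ and $\sigma\in\R$. Let $N=(\R/4L\mathbb Z)\times[0,1]$, with coordinate $Z=x+iy$. All unknowns are even about $x=\pm L$, so we describe them for $|x|\le L$. We call $\{y=1\}$ the \emph{top}. Given $\ell\in[\ell_-,\ell_+]$, we divide $\{y=0\}$ into
\[
I_1=[-L,0],\qquad I_2=[0,\ell],\qquad I_3=[\ell,L],
\]
and $a_i$ is to vanish on $I_i$. The horizon area is $\mathcal A=4\pi^2\int_{I_2}a_1a_3e^\lambda dx$, where $h=e^{2\lambda}|dZ|^2$.

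Let $\lambda_0$ equal $-\frac12\log|Z-Z_0|$ near each corner $Z_0$, cut off radially at distance $\frac14\min(\ell,1)$. Then $h_0=e^{2\lambda_0}|dZ|^2$ has right-angled corners, with smooth coordinate $\zeta=2\sqrt{Z-Z_0}$. We write $\lambda=\lambda_0+l$. Let $\chi(x)=\chi_0(x/L)$, where $\chi_0:\R\to[0,1]$ is a fixed smooth function, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-\frac34,\frac34]$. Let $[\,\cdot\,]_J$ be the nearest point projection to an interval $J$, and set
\[
\alpha=\Big[m_0^{-1}\min_{\rm top}m-1\Big]_{[0,1]}\cdot\Big[2-L^{-1}\max_{\rm top}(me^{-\lambda})\Big]_{[0,1]} .
\]
Here $m_0$ is a large universal constant, fixed in Lemma \ref{collar}. The factor $\alpha$ keeps the boundary data under control, and we will see that it is eventually equal to $1$.

\begin{prop}\label{exist}
There are $\ell$ and a smooth Einstein metric \eqref{ansatz} with these rods, such that:
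\begin{enumerate}
\item $\max l=\sigma$ and $\ell=[\ell+A-\mathcal A]_{[\ell_-,\ell_+]}$.
\item On the top, $T$ and $u_2-u_3$ are constant, $T_y>0$, and $\partial_xa_1=\frac23\alpha\chi e^\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
View $N$ as the orbit space of a flat solid torus with radial variable $y$. Let $U_i$ be the harmonic function on it that vanishes on the top, has the singularity $\log y$ along $I_i$, and differs from $\frac12\log(|Z-Z_0|\pm(x-x_0))$ by a smooth function at the corners of $I_i$. Then $\sum U_i=\log y$.

Consider the closed convex set of triples $(l,\tau,\ell)\in C^0(N)\times[0,1]\times[\ell_-,\ell_+]$ with $l$ even and $l\le\sigma$. Given a triple, put $W=\frac12\log(1+\tau\int_{-L}^x\chi e^\lambda)$ on the top, and solve in turn the linear equations
\begin{gather}
\Delta_0\rho=12e^{2\lambda}\rho,\qquad \dv_0(\rho\nabla_0\hat u_i)=4e^{2\lambda}\rho,\label{sys1}\\
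\Delta_0\lambda'=\sum_{i<j}\nabla_0\hat u_i\cdot\nabla_0\hat u_j-2e^{2\lambda}.\label{sys2}
\end{gather}
At the rods we require that $\rho=0$, that $\hat u_i-U_i$ is bounded, and that $l'=\lambda'-\lambda_0$ satisfies the Neumann condition. On the top we require
\begin{equation}\label{bc}
\rho=1,\qquad \hat u=We_1,\qquad \lambda'_x=(\log\rho_y)_x+\rho_y^{-1}\sum\hat u_{i,x}\hat u_{i,y}.
\end{equation}
The last expression is odd about $x=\pm L$, so it has a periodic primitive. We fix the free constant by $\max l'=\sigma$. By uniqueness, $\sum\hat u_i=\log\rho$. Let $\kappa_i=e^{-\lambda}\partial_ye^{\hat u_i}$ at the midpoint of $I_i$, and let $a_i=e^{\hat u_i}/\kappa_i$. Finally set $\tau'=\frac23\alpha\kappa_1$ and $\ell'=[\ell+A-\mathcal A]_{[\ell_-,\ell_+]}$. If $\alpha>0$, then $\kappa_1^{-1}=a_1(-L,1)\ge m_0$, so $\tau'\le1$.

To estimate these problems, let $M_k$ be the smooth compact manifold over $(N,h_0)$ with fiber $(S^k)^3$, in which the $i$-th sphere collapses along $I_i$. The equations for $\rho/y$, $\hat u_i-U_i$ and $l'$ are uniformly elliptic with bounded coefficients on $M_2$, $M_1$ and $M_0$ respectively. Their right sides contain terms $\langle\nabla U_i,\nabla U_j\rangle_{h_0}$ with $i\ne j$, which are smooth. They also contain terms $\langle\nabla U_i,\nabla v\rangle_{h_0}$, where $v$ is an unknown that has already been found. These are controlled by the first two derivatives of $v$ on $M_1$ or $M_2$.

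Since $0<e^{2l}\le e^{2\sigma}$, we get $c\le\rho/y\le1$, and $\rho_y\ge1$ on the top. We also get $W^{2,r}$ bounds for all $r<\infty$ on $\rho/y$ and, away from the top, on $\hat u_i-U_i$. Near the top, $\hat u_i$ is the sum of a $W^{2,r}$ function and a harmonic function with Lipschitz boundary values. So $\hat u_{i,y}$ is bounded in $L^r$ on the top by M.~Riesz's theorem. Hence $l'$ is bounded in a H\"older space. The map $(l,\tau,\ell)\mapsto(l',\tau',\ell')$ therefore has precompact image, and it is continuous by uniqueness for the linear problems. By Schauder's theorem it has a fixed point. The fixed point is smooth, since each pass through \eqref{sys1}--\eqref{bc} gains a derivative. It satisfies (1) and (2).

It remains to check the trace-free part of \eqref{einstein}. Let $\Theta\,dZ^2$ be the $(2,0)$-part of
\[
E=\rho\sum a_i^{-1}\nabla^2a_i=\nabla^2\rho-\rho\sum_{i\ne j}du_i\,du_j .
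\]
Differentiating and using \eqref{sys1}, we get
\[
\partial_{\bar Z}\Theta=\tfrac12\rho_Z\Big(\sum_{i<j}\nabla_0u_i\cdot\nabla_0u_j-2e^{2\lambda}-\Delta_0\lambda\Big)=0 .
\]
The tensor $E$ is smooth and odd under reflection in each rod, so $\Theta$ is imaginary on the rods. At a corner, $E$ vanishes and is invariant under $\zeta\mapsto-\zeta$. So $E=O(|\zeta|^2)$ and $\Theta$ is bounded. On the top, $\Theta$ is real by \eqref{bc}. Thus $\Theta^2$ is a real constant that is both nonpositive and nonnegative, and $\Theta=0$.

The trace of \eqref{einstein} is \eqref{sys2}. On $I_i$, the equation $E_{xy}=0$ says that $|\nabla a_i|$ is constant. It equals $1$ by the choice of $\kappa_i$, so $g$ is smooth.
\end{proof}

\subsection{Uniform estimates}
In this subsection $g$ is a metric from Proposition \ref{exist}. On the top we have $p=\alpha\chi e_1/(3a_1)$. So the definition of $\alpha$ gives the universal bound
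\begin{equation}\label{tame}
m|p|+m^2|p_t|\le C .
\end{equation}
The first lemma describes the region where all three circles are large.

\begin{lem}\label{collar}
There are universal constants $m_1\ll m_0$ and $C$ such that the following holds if $m\ge m_0$ on the top.
\begin{enumerate}
\item $|\nabla w|\le C/m$ and $\gamma\le C(1+1/m)$ on $N$.
\item The set $\Omega=\{m\ge m_1\}$ is foliated by gradient lines of $T$ running from $\{m=m_1\}$ to the top. Let $s$ be constant on these lines, with $m\,ds$ the length element of the top. Then on $\Omega$,
\begin{gather*}
h=\gamma^{-2}(dT^2+\mu^2ds^2),\qquad \gamma=1+O(m^{-2}),\qquad \mu=m+O(1),\\
\partial_T\log m=1+O(m^{-1}),\qquad |\partial_s\log\mu|+|\partial_sw|\le C .
\end{gather*}
\item Suppose that $\Delta v=0$ and $|v|\le1$ on $\Omega\cap\{|s-s_0|\le1\}$, and that $v=V(s)$ on the top, with $|V'|+|V''|\le\epsilon\le1$. Then $|v-V|\le C(\epsilon m^{-2}+m^{-3})$ where $|s-s_0|\le\frac12$.
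\end{enumerate}
\end{lem}

\begin{proof}
(1) At the rods and corners, $\limsup mz\le1$. So by Lemma \ref{key}, a large maximum of $mz$ lies on the top. There $(mz)_t=0$. Together with $\Delta w=0$, \eqref{frame} and \eqref{tame} this gives, with $p_e=\langle p,e\rangle$ and $q_e=\langle q,e\rangle$,
\begin{align*}
(\log mz)_n&=-k-2\gamma+2\langle\bar e,q\rangle+\frac{3\gamma p_e^2}{z^2}-\frac{(p_e)_t+2p_e\langle\bar e,p\rangle}{q_e}\\
&\le-\frac{1+(\gamma-|q|)^2}{\gamma}+\frac{C\gamma}{m^2z^2}+\frac C{m^2z}.
\end{align*}
Note that $|q|\le z$. If $\gamma\ge2z$, the right side is negative when $mz$ is large. If $\gamma\le2z$, it is negative when $m_0$ is large. So $mz\le C$.

The function $\gamma m/(1+m)$ has $\limsup$ at most $1$ at the rods and corners. Where it is large, $\gamma\gg1+|\nabla w|$, so it strictly decreases in the direction $n$ by \eqref{frame}. Hence its maximum is bounded.

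(2) Where $m$ is large, $\gamma_n=2-2\gamma^2+O(m^{-2})$ and $(\log m)_n=\gamma+O(m^{-1})$. Suppose $\gamma<\frac12$ at such a point. The descending gradient line reaches a critical point within distance $\frac12$, and this is a nondegenerate minimum by \eqref{hess}. Every gradient line leaving this minimum has $\gamma\ge\frac12$ after distance $\frac12$, and then runs to the top with $m$ increasing. The union of these lines is open and closed in $N$ but contains no rod, which is absurd.

So $\gamma\ge\frac12$ where $m$ is large. The two equations now give the foliation and the estimates for $\gamma$ and $m$. The estimates for $\mu$ follow by integrating $\partial_T\log\mu=4\gamma^{-2}-3$ from the top, where $\mu=\gamma m$, and using $\gamma_t=O(m^{-2})$.

(3) We have $\Delta=\gamma^2(\partial_T^2+(\mu^{-1}\partial_s)^2)+4\partial_T$. Let $X\asymp1/m$ be a constant multiple of $e^{-T}$. Then $|\Delta V|\le C\epsilon X^2$, and for $m_1$ large, $\Delta X^2\le-3X^2$ and $\Delta X^3\le-2X^3$. If $B$ is large and $|s_1-s_0|\le\frac12$, then a fixed multiple of
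\[
(s-s_1)^4+B(s-s_1)^2X^2+B^2(\epsilon X^2+X^3)
\]
is a barrier for $\pm(v-V)$. Evaluate it at $s=s_1$.
\end{proof}

Next we turn to the rods. A bound on $|\Rm|$ gives $|\nabla^2a_i|\le Ca_i$, so $\nabla a_i$ is almost a parallel unit field near $I_i$. It is the inner normal along $I_i$, and it is tangent to the other rods. It follows that the rods have length at least $c$, and have embedded collars of width $c$ in which $a_i\asymp d(\cdot,I_i)$. In particular, $N$ is non-collapsed at bounded distance from the rods.

\begin{lem}\label{curv}
Suppose that, after multiplying $g$ by a constant $\ge1$, we have $\gamma+|\nabla w|\le C_0$ within distance $1/C_0$ of the top. Then $|\Rm|\le C$ at distance at least $1/(2C_0)$ from the top. Here $C$ depends only on $C_0$ and on a positive lower bound for either $\ell$ or the rescaled area $\mathcal A$.
\end{lem}

\begin{proof}
Otherwise, rescale a sequence of counterexamples at points that maximize $|\Rm|\min(1,d(\cdot,\mathrm{top}))^2$. By Lemma \ref{interior}(1), these points stay at bounded rescaled distance from the rods. Divide each $a_i$ whose rods disappear by its value at the base point. A subsequence converges to a non-flat metric as in Lemma \ref{flat}, which must have a compact rod.

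By parabolicity, there are compactly supported functions that equal $1$ on this rod and have arbitrarily small Dirichlet energy. On the annulus, a function that equals $1$ on a rod and $0$ on the top has energy at least the $x$-length of the rod. So the compact rod is the limit of $I_2$ or its mirror image, and $\ell\to0$. Since the rescaled horizon converges, also $\mathcal A\to0$.
\end{proof}

Let $\tilde u_i$ be the smooth solution of $\Delta\tilde u_i=4$ on the 5-manifold with $\tilde u_i=u_i$ on the top. The next lemma shows that a circle is not small near the rods of the other circles.

\begin{lem}\label{thick}
Suppose that the hypothesis and conclusion of Lemma \ref{curv} hold without rescaling. Then $u_i\le\tilde u_i\le\log(1+a_i)+C$. Moreover, $\tilde u_i\le u_i+C$ outside the collar of $I_i$, and $|\nabla\tilde u_i|\le C$ away from the top. The constant $\tilde u_2-\tilde u_3$ is bounded, and on $I_i$ we have $|\tilde u_i|\le C$ and $\tilde u_j\ge-C$ for all $j$.
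\end{lem}

\begin{proof}
By Lemma \ref{interior}(1) and the hypotheses, $|\nabla a_i|^2\le C(1+a_i^2)$. So for small $\delta$, the smooth function
\[
\log a_i+\int_{a_i}^\infty(1+b^2)^{-\delta}\,\frac{db}b
\]
has Laplacian at most $4$, and bounds $\tilde u_i$ from above. The function $\tilde u_i-u_i$ is positive and harmonic off $I_i$. It is bounded on the edge of the collar, and hence outside it. The Harnack inequality and the gradient estimate now give $|\tilde u_i|\le C$ near $I_i$, and the gradient bound.

At the corner $x=\ell$ we see that $\tilde u_2-\tilde u_3$ is bounded. The harmonic function $f=\tilde u_1-\tilde u_2$ is bounded at the corner $x=0$, and is nondecreasing along the top for $|x|\le L$. We claim that it is also nondecreasing along the rods, which proves the last assertion. If $f(x,0)>b>f(x',0)$ with $x<x'$, the maximum principle joins these two points to the top by paths in $\{f>b\}$ and $\{f<b\}$. By reflection we may take the paths in the rectangle $|x|\le L$. They are disjoint, so they arrive in the same order, a contradiction.
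\end{proof}

\begin{prop}\label{uniform}
There are $L_0$ and $C$, depending only on a positive lower bound for $\ell$, such that if $L\ge L_0$ and $m\ge m_0$ on the top, then
\[
C^{-1}(1+m)\le e^l\le C(1+m).
\]
Moreover, every point of $N\setminus\Omega$ is within distance $C$ of the rods and of $\Omega$.
\end{prop}

\begin{proof}
Lemmas \ref{collar}--\ref{thick} apply. We work on the universal cover of the annulus.

\emph{Step 1: paths from the rods to the top.} For small $\delta$, the function $f=\log\sum e^{-\delta\tilde u_i}$ satisfies $\Delta f\le-2\delta$ and $f\ge-C$ outside $\Omega$, and $f\le C$ on the rods. Let $d$ be the distance to the orbit over a rod point. By Laplacian comparison, $f+c\sqrt{1+d^2}$ is superharmonic outside $\Omega$. So the rod point is joined to $\Omega$ by a path of bounded length. Continue this path to the top along a gradient line. It has bounded length in $\tilde h=(1+m)^{-2}h$.

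\emph{Step 2: distortion.} Every point in $\Omega$, or at bounded distance from the rods, has a conformal chart by a disc, half-disc or quarter-disc of definite size in which $\tilde h$ is uniformly equivalent to the Euclidean metric. Near the rods this follows from Lemma \ref{curv}. In $\Omega$ it follows from Lemma \ref{collar}, since a constant multiple of $e^{-2T}h$ is locally comparable to $\tilde h$ and has bounded curvature and boundary curvature.

We apply Koebe's theorems to $Z$, or to $\sqrt{Z-Z_0}$ at a corner, after reflection. They show that $|dZ|_{\tilde h}\le C$, and that $e^l/(1+m)$ satisfies a Harnack inequality in these charts. Since $y$ goes from $0$ to $1$ along the paths of Step 1, we get $e^l\asymp1+m$ near them. Also, $x$ changes by a bounded amount along each path, and arcs of $\{y=0\}$ of bounded $x$-length have bounded length.

\emph{Step 3: the top.} Let $o,o'$ be the endpoints of two such paths that start at bounded $x$-distance. We claim that $|s(o)-s(o')|\le C$ if $L$ is large. The proof is a quantitative form of Frankel's second variation argument \cite{Frankel}; compare \cite{WY}.

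Suppose that the claim fails along a sequence with $L\to\infty$. By construction, $|w(o)-w(o')|\le C$, $m(o)\asymp m(o')$, and
\begin{equation}\label{short}
d(o,o')\le\log m(o)+\log m(o')+C .
\end{equation}
The arc $oo'$ has bounded $x$-length, so $a_1$ is monotone on it, and $\chi$ varies on it by $O(1/L)$. Thus $m|p|=\alpha\chi\omega_1/3$ has bounded integral with respect to $s$, and $\omega_1$ varies by a bounded factor. Since the $s$-length tends to infinity, $m|p|\to0$ on the arc and on any extension of bounded $s$-length. In particular, $m$ is constant up to a factor $1+o(1)$ near each endpoint.

By Lemma \ref{collar}(2) and comparison with the hyperbolic plane, the reverse of \eqref{short}, with $-C$ in place of $C$, holds for any two top points whose $s$-coordinates differ by at least $1$. So for fixed $\epsilon>0$ the function
\[
d(\tilde o,\tilde o')+\epsilon\big(s(\tilde o)-s(o)\big)^2+\epsilon\big(s(\tilde o')-s(o')\big)^2
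\]
has a local minimum within $s$-distance $C/\sqrt\epsilon$ of $(o,o')$, at which \eqref{short} still holds. The surface $N$ is convex, so the distance $d$ is realized by an interior geodesic. It meets the top at angles $\phi=O(\sqrt\epsilon/m)$ to the normal.

For a function $f$ on the geodesic that equals $1$ at both ends, the second variation formula and integration by parts give
\begin{gather*}
\int(f'^2-Kf^2)\ge\sum_{\rm ends}\frac k{\cos\phi}-\frac{C\epsilon}{m^2},\\
\sum_i\int\Big(f'^2+\frac{a_i''}{a_i}f^2\Big)\ge\sum_i\Big[\frac{a_i'}{a_i}\Big]_0^d=\sum_{\rm ends}3\gamma\cos\phi .
\end{gather*}
Add these, use \eqref{einstein} and \eqref{H}, and choose $f$ with $f''=f$. We obtain
\[
8\tanh(d/2)\ge8-(C\epsilon+o(1))m^{-2}.
\]
By \eqref{short} the left side is at most $8-cm^{-2}$. This is a contradiction for small $\epsilon$.

\emph{Step 4: the interior.} By Step 3, each point of $N\setminus\Omega$ lies on, or is enclosed by, a closed curve of bounded length. The curve consists of two paths from Step 1, an arc of $\{y=0\}$ and an arc of $\{m=m_1\}$. The harmonic functions $\tilde u_i-\tilde u_j$ have bounded oscillation on the curve, and hence inside it. So by Lemmas \ref{thick} and \ref{interior}, we have $\Delta_hT\ge c$ and $\gamma\le C$ on the part $U$ of the inside that has distance at least $D$ from the curve.

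Integrating against a cutoff function shows that $U$ has bounded area. A disc in $U$ has area at most $C$ times its perimeter. By the Gauss-Bonnet theorem, a simple geodesic loop encloses area at least $c$, so $U$ contains no short geodesic loops. Hence all points of $U$ are at bounded distance from the curve. Step 2 now applies to all of $N$.
\end{proof}

It remains to show that the circles on the top become large when $\sigma$ does.

\begin{lem}\label{small}
If $\min_{\rm top}m<m_0$, then $\sigma\le C(\ell_-,L)$.
\end{lem}

\begin{proof}
Here $\alpha=0$. So on the top $p=0$, and $\rho,\gamma$ are constants $\rho_*,\gamma_*$. By Lemma \ref{pressure}, $\Pi$ attains its positive maximum on the top. By \eqref{model} and \eqref{frame}, this gives $\gamma_*>1$, $|q|\le\gamma_*$ on the top, and $|\nabla\rho|\le3\rho_*\gamma_*$ everywhere.

So $\{\rho=\rho_*/2\}$ has distance at least $c/\gamma_*$ from $\partial N$, and $|\nabla w|\le C\gamma_*$ there by Lemma \ref{interior}. By Lemma \ref{key} for $e^Tz$, the same bound holds on $\{\rho\ge\rho_*/2\}$. Thus Lemma \ref{curv} applies to $\gamma_*^2g$.

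If $\gamma_*\le2$, then Lemma \ref{thick} applies. All $\tilde u_i-\tilde u_j$ are then bounded constants, so $\rho_*\le C$, and $\Pi\ge c$ somewhere on the rods. Hence $\gamma_*\ge1+c$ in all cases.

Let $S$ be the length of the top. By \eqref{H} and mean curvature comparison, every point is within distance $2\operatorname{arccoth}\gamma_*\le C/\gamma_*$ of the top, and $\int_N\rho\le\rho_*S/4$. Integrating $\Delta_h\rho=12\rho$ and using $\rho\le\rho_*y$, we get $3(\gamma_*-1)S\le4L$. So $\gamma_*^2h$ has bounded diameter, curvature and boundary curvature, and its boundary has collars of definite width. Step 2 above gives $\gamma_*e^l\le C$.
\end{proof}

\section{Asymptotic geometry of the limits}\label{s3}

In this section we let the top go to infinity, and we classify the limits that can occur at the ends.

Fix a large $L$ and let $\sigma\to\infty$. By Lemma \ref{small}, Proposition \ref{uniform} applies. On the top, it gives $me^{-\lambda}\le C$, $\max m\ge ce^\sigma$ and $|\partial_x\log m|\le C$. Hence $\min_{\rm top}m\to\infty$, and eventually $\alpha=1$.

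Now take any sequence of these metrics with $L\to\infty$, $\min_{\rm top}m\to\infty$ and $\ell$ bounded below, and translate points $x_j\in[-L,L]$ to the origin. Divide each $a_i$ that tends to infinity by a constant, but let $m$ and $\omega_i$ denote the limits of the original functions. By Proposition \ref{uniform}, a subsequence converges smoothly to a complete Einstein metric over $\R\times[0,1)$ with
\[
e^l\asymp1+m\asymp(1-y)^{-1}.
\]
We call such a metric a \emph{limit}. By a diagonal argument, limits of translates of limits are again limits.

Lemma \ref{collar} passes to the limit, with the top at $T=\infty$, where $ds\asymp dx$. We mark values there by the superscript $\infty$. Then $\partial_sw^\infty=\frac13\varepsilon e_1$, where $\varepsilon=\chi\omega_1^\infty$ and $\chi\in[0,1]$ is now a constant. We call $\varepsilon$ the \emph{slope}. By Lemma \ref{collar}(3) and interior estimates,
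\begin{equation}\label{pq}
\Big|p-\frac{\varepsilon}{3m}e_1\Big|+|q|\le C(\varepsilon m^{-2}+m^{-3}).
\end{equation}
If the slope is zero, then $e^T\asymp m$ on $\Omega$, and \eqref{dQ} gives $\partial_TQ=O(m^{-2})$ and $\partial_sQ=O(m^{-1})$. So in this case
\begin{equation}\label{Qinf}
Q\text{ converges uniformly to a constant }Q^\infty\text{ as }m\to\infty .
\end{equation}

On the top of the approximating metrics, $\beta=a_2/a_3$ is a constant. By Lemma \ref{thick}, $\beta\asymp1$, and $r=a_1/a_2$ satisfies $r\asymp1$ at $x=0$. Moreover,
\begin{equation}\label{r}
\partial_s\log r=\chi\omega_1=\frac{\chi}{1+(1+\beta)r}.
\end{equation}
So if $x_j\to+\infty$, the slope is zero. If $x_j\to-\infty$, then $m=a_1$, the only rod is $I_1$, and the slope is the constant $\chi$.

We will often use the following remark. Suppose that a function built from the metric tends uniformly to a constant as $m\to\infty$. If its supremum or infimum is finite and differs from that constant, then it is attained on a limit of translates. For example, suppose that a limit has only one rod $I_i$, and let $j,k$ be the other indices. Then $u_j-u_k$ is smooth, bounded, harmonic, and constant at infinity. So it is constant, and $dw$ has rank at most one.

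\begin{lem}\label{nomin}
On a limit with one rod, $Q$ has no local minimum off the rod.
\end{lem}

\begin{proof}
First we show that the smooth function $\psi=(K+1)/3=|\nabla w|^2-\gamma^2+1$ is less than $3$. It tends to zero as $m\to\infty$, so otherwise we may assume that it has a maximum $\ge3$. Near that point $z=|\nabla w|\ne0$. Combining \eqref{logz} and \eqref{gamma}, we find
\begin{multline*}
\tfrac12\Delta\psi+T_\nu\psi_\nu+\Big(2-\frac{4\psi}{z^2}\Big)\nabla T\cdot\nabla\psi\\
=4\psi\Big(\psi-3+\gamma^2-T_\nu^2+\frac{2\psi\gamma^2}{z^2}\Big)+\frac{|\nabla\psi|^2}{2z^2}.
\end{multline*}
If the maximum is on the rod, approach it along the normal geodesic. The left side tends to $\frac12\Delta\psi+\nabla^2\psi(n,n)\le0$. The right side has a positive limit, since $\gamma/z\to1$. This is impossible. If the maximum is off the rod, the strong maximum principle gives $\psi\equiv3$ and $\gamma\equiv0$ nearby, contradicting $\Delta T=4$.

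Now suppose that $Q$ has a local minimum. If $\gamma\ne0$ there, then $Q$ is locally constant by Lemma \ref{pressure}, and so is $w$ by \eqref{dQ}. This contradicts unique continuation. If $\gamma=0$, then $z^2=\psi-1<2$. When $z>0$, equations \eqref{hess} and \eqref{dQ} give
\[
\nabla^2Q(\nu,\nu)=-2e^{4T}z^2(2-z^2)<0 .
\]
When $z=0$, we have $\nabla^2T=2h$ at the point, and the leading nonconstant term of $w$ is a homogeneous harmonic polynomial. Along a ray on which the gradient of this polynomial is radial, $Q$ strictly decreases by \eqref{dQ}.
\end{proof}

The first part of the next theorem is a uniqueness statement for the soliton within our class; see \cite{GSW} for one with compact conformal infinity.

\begin{theorem}\label{rigid}
Consider a limit with one rod.
\begin{enumerate}
\item If the slope is $0$, it is the solution \eqref{model}, that is, the soliton up to relabelling the circles.
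\item If the slope is $1$, it is hyperbolic. More precisely, $u_2-u_3$ is constant and, with $r=a_1/a_2$, we have $h=du_2^2+a_2^2dr^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Since $Q\to+\infty$ at the rod, Lemma \ref{nomin} and \eqref{Qinf} give $Q\ge Q^\infty$. By Lemma \ref{pressure}, $0<\sup\Pi\le\max(3Q^\infty,0)$. So $Q^\infty>0$, and $\gamma>1$ on this limit and on all limits of its translates. The minimum principle in Lemma \ref{pressure} now shows that $\Pi$ is constant. Then \eqref{frame} gives $\langle p,q\rangle=0$ and $|q|>|p|$. Since $dw$ has rank one, $p=0$. So $\gamma$, $w$ and $k$ are the functions of $T$ determined by \eqref{model}.

(2) We first claim that there is $m_2$ such that $Q>0$ on $\{m\ge m_2\}$, in every limit with $x_j\to-\infty$. Along a gradient line, normalize $\rho$ so that $e^T\asymp m$. By \eqref{dQ} and \eqref{pq}, for $m\ge C$,
\[
\partial_TQ=2e^{4T}(|p|^2-|q|^2)\ge c\varepsilon^2m^2-Cm^{-2}.
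\]
On the soliton, $Q\ge c_0>0$. Choose $m'$ so large that the last term contributes less than $c_0/4$ above the level $m'$. By (1) and compactness, there is $\varepsilon_0>0$ such that $Q\ge c_0/2$ at that level when $\varepsilon\le\varepsilon_0$. When $\varepsilon\ge\varepsilon_0$, the first term makes $Q$ positive at a uniform level. This proves the claim.

Next, $Q$ is uniformly bounded below on $\{x\le0,\ m\le m_2\}$ along the approximating sequence. Otherwise, since $Q\ge-e^{4T}$, its minimum points satisfy $x_j\to-\infty$ along a subsequence. In the limit based at these points, $Q$ has a nonpositive minimum over $\{m\le m_2\}$. By the claim this is a local minimum, contradicting Lemma \ref{nomin}.

In forming any limit with $x_j\to-\infty$, the function $Q$ is divided by constants that tend to infinity. So $Q\ge0$ on every such limit, and then $\gamma>1$ by Lemma \ref{nomin}.

Now let the slope be $1$. Put $\xi=\nabla u_1$, $\eta=\nabla u_2=\nabla u_3$, and
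\[
X=1-|\eta|^2,\qquad Y=1-\xi\cdot\eta,\qquad P=9a_1^2(\gamma^2-1).
\]
Equation \eqref{einstein} reads $\nabla(\xi+2\eta)=(3+X+2Y)h-\xi\otimes\xi-2\eta\otimes\eta$. It gives
\begin{equation}\label{P}
\nabla P=6a_1^2V,\quad V=-X\xi+2(X+Y)\eta,\quad \dv_gV=6X^2+4XY+2Y^2 .
\end{equation}
At a zero of $V$, the vectors $\xi,\eta$ are independent. Otherwise, solving $V=0$ would give $\gamma=2|\eta|/(1+|\eta|^2)\le1$. So $|X|+|Y|\le C|V|$ locally off the rod, and hence $|\Delta P|\le C|\nabla P|$.

We have $P\to1$ uniformly at the rod, since $|\nabla a_1|=1$ there. By \eqref{dQ} and \eqref{pq}, also $P\to1$ uniformly as $m\to\infty$. The strong maximum and minimum principles give $P\equiv1$. Then $X=Y=0$ and $|\xi-\eta|=1/a_1$, which is the assertion.
\end{proof}

\section{Existence of plasma balls}\label{s4}

In this section we prove Theorems \ref{main} and \ref{large} and the corollary. First we relate the area to $\ell$.

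\begin{lem}\label{area}
For the metrics of Proposition \ref{uniform}, $\mathcal A\to0$ as $\ell\to0$, and $\mathcal A\to\infty$ as $\ell\to\infty$. Moreover, $\mathcal A$ is bounded when $\ell$ is bounded. These statements are uniform in the other parameters.
\end{lem}

\begin{proof}
Suppose $\mathcal A\ge A_0>0$. Then Lemma \ref{curv} bounds the curvature in terms of $A_0$, so $I_2$ has length at least $c$. Steps 1 and 2 of the proof of Proposition \ref{uniform} use only this curvature bound, and give $|dZ|_h\ge c$ near the middle of $I_2$. Hence $\ell\ge c(A_0)$.

If $\ell\ge1$, then $a_1,a_3,e^\lambda\ge c$ on $I_2$ away from its ends, by Lemma \ref{thick} and Proposition \ref{uniform}. So $\mathcal A\ge c\ell$. The same results bound $\mathcal A$ when $\ell$ lies in a compact subset of $(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{area}, choose $\ell_\pm$ such that $\mathcal A<A$ when $\ell=\ell_-$, and $\mathcal A>A$ when $\ell=\ell_+$. For large $L$ and $\sigma$, Proposition \ref{exist}(1) then forces $\mathcal A=A$. Let $g$ be a limit with $x_j=0$. Its rods are $(-\infty,0]$, $[0,\ell]$ and $[\ell,\infty)$. So it is a complete Einstein metric on $\R^2\times S^3$, and its horizon is a 3-sphere of area $A$. Equation \eqref{r} holds at infinity with $\chi=1$.

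To prove (2), we need a finer estimate for the harmonic function $v=\log r$ as $x\to+\infty$. There $\omega_1^\infty\asymp1/x$ by \eqref{r}. The function $G(x)=\sup_y|v(x,y)-v^\infty(x)|$ is bounded for large $x$. Put
\[
\bar G=\sup_{|x'-x|\le C}G(x')+C/x .
\]
With suitable constants, $\bar G$ bounds $|v-v^\infty(x)|$ on a strip around $\{x\}\times[0,1)$, as well as the first two derivatives of the boundary values. On this segment, Lemma \ref{collar}(3) gives $|v-v^\infty(x)|\le\bar G/2$ where $m\ge C$. The Harnack inequality then gives $G(x)\le(1-c)\bar G$. Iterating, we obtain
\begin{equation}\label{G}
G(x)\le C\omega_1^\infty(x).
\end{equation}

It suffices to check the decay of $g-\Psi^*g_\beta$ along three kinds of divergent sequences.

Suppose first that $m$ is bounded and $x\to-\infty$. Then $a_3\to\infty$ and $a_2/a_3\to\beta$. As $a\to\infty$, the metric \eqref{soliton} approaches
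\begin{equation}\label{hyp}
a^{-2}da^2+a^2d\theta_3^2+\beta^2a^2(dr^2+r^2d\theta_1^2+d\theta_2^2).
\end{equation}
So the decay follows from Theorem \ref{rigid}(2).

Suppose next that $m\to\infty$. By Lemma \ref{collar}, $a_2/a_3\to\beta$ and $\nabla u_3-n\to0$. By \eqref{G} we may apply Lemma \ref{collar}(3) to a fixed multiple of $\hat v=(v-v^\infty(s_0))/\omega_1^\infty(s_0)$. This gives $a_2\nabla r-t\to0$, where $t$ points in the direction of increasing $s$. So $g$ again approaches the pullback of \eqref{hyp}. Interior estimates give the decay of the derivatives.

Suppose finally that $m$ is bounded and $x\to+\infty$. The limit is the soliton by Theorem \ref{rigid}(1), and $s$ is a Cartesian coordinate on it. By \eqref{G}, the functions $\hat v-(s-s_0)$ subconverge to a bounded harmonic function that vanishes at $m=\infty$, and hence to zero. Since $r\omega_1=\omega_2$, it follows that $dr\to\omega_2^\infty ds$. On the soliton, $a_2|\nabla s|$ is the constant $1/\omega_2^\infty$. So $\Psi$ converges smoothly to a local isometry onto $g_\beta$.

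In particular, outside a compact set, $(r,a_3)$ is a local diffeomorphism into the closed quadrant. It tends to infinity at infinity, and it maps $I_1$ and $I_3$ to the two axes. So it is a covering over the complement of a large compact set. There is only one sheet, because $a_3$ is monotone along the end of $I_1$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
By Lemma \ref{area}, $\ell_j\to\infty$. So all our estimates are uniform in $j$, and the pointed limits of $g_j$ are limits in the sense of Section \ref{s3}. Dividing $a_1$ by a constant that tends to infinity corresponds to opening the $\theta_1$-circle to a line.

A limit based at the rim has slope zero and two infinite rods $I_2,I_3$. By Theorem \ref{rigid}(1), it converges to the black brane along $I_2$ and to the soliton along $I_3$. This proves (2).

By \eqref{Qinf}, both ends have $\Pi=3Q^\infty$. So $|\nabla\rho|$ has the same value on their rods. Let $\alpha_1:\alpha_2:\alpha_3$ be the constant ratios of the $a_i$ at infinity. By \eqref{soliton}, the solution with rod $I_i$ has $a_k=\alpha_k/(2\alpha_i)$ on that rod, for $k\ne i$. Therefore
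\[
\frac{\alpha_1\alpha_3}{4\alpha_2^2}=\frac{\alpha_1\alpha_2}{4\alpha_3^2},
\]
so $\alpha_2=\alpha_3$. This holds for every subsequential limit, so $\beta_j\to1$. Assertion (1) now follows from Theorem \ref{rigid}(1).

Finally, consider the part of $I_2$ that is far from both of its ends, and let $\varsigma$ be the arclength from the center. By (1), the coordinate $s$ extends along the gradient lines of $T$ down to this part of $I_2$. On the black brane, both $a_1/a_3$ and $a_3|\nabla s|$ are constant along these lines. Since $dr^\infty=\omega_2^\infty ds$ and $\beta_j\to1$, we get
\[
a_3=\tfrac12+o(1),\qquad a_1=\big(\tfrac12+o(1)\big)r^\infty,\qquad d\varsigma=\big(\tfrac12+o(1)\big)dr^\infty .
\]
So $a_1=(1+o(1))\varsigma$ there. Neighborhoods of bounded size of the two ends contribute $O(R_j)$ to the area. Hence $A_j=4\pi^2\int a_1a_3\,d\varsigma=(1+o(1))\pi^2R_j^2$.
\end{proof}

Corollary \ref{wall} follows from Theorem \ref{large}. Indeed, on the limit at the rim, $w^\infty$ is constant, $a_2/a_3\to1$ and $\mu/m\to1$. So $m^{-2}g$ induces the stated flat metric at infinity.

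\end{document}
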